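\documentclass[12pt,reqno]{amsart}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\Xsf}{X^{\mathrm{sf}}}
\newcommand{\SL}{\mathrm{SL}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Exact solution of Hitchin's equations by wall-crossing]{On the exact solution of Hitchin's equations \\ by wall-crossing}
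\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give an exact convergent formula for the harmonic metric of any non-nilpotent $\SL_2(\RR)$-Higgs bundle on a compact Riemann surface, once the Higgs field is scaled to be sufficiently large. The formula is a sum over straight segments in the flat metric of a quadratic differential, whose zeros may have arbitrary order. For differentials with simple zeros, we obtain such a formula for all $\SL_2(\CC)$-Higgs bundles, proving a proposal of Gaiotto, Moore, and Neitzke for solving Hitchin's equations by wall-crossing.
\end{abstract}

\maketitle

\section{Introduction}

A stable Higgs bundle on a compact Riemann surface carries a canonical Hermitian metric, the solution of Hitchin's equations~\cite{Hitchin}. In rank two, these equations govern equivariant harmonic maps to hyperbolic space~\cite{Donaldson}. In particular, they govern the harmonic maps between closed hyperbolic surfaces that parametrize Teichm\"uller space by quadratic differentials~\cite{Hitchin,Wolf}. Much is known about the asymptotics of solutions as the Higgs field grows \cite{Wolf,Minsky,MSWW,Mochizuki,MochizukiSzabo,HeHornLi}, but these results give approximations rather than formulas.

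A quadratic differential also has an enumerative theory. Its finite-length trajectories are counted by BPS invariants~\cite{BridgelandSmith}, which obey the Kontsevich-Soibelman wall-crossing formula~\cite{KS}. Gaiotto, Moore, and Neitzke~\cite{GMN1,GMN2} argued that these invariants describe the Stokes phenomenon for a family of flat connections attached to a solution of Hitchin's equations. For differentials with poles, Allegretti~\cite{Allegretti} proved an analytic form of the wall-crossing formula and identified the resulting automorphisms with changes of Fock-Goncharov coordinates~\cite{FockGoncharov}. In~\cite[Section~9]{GMN3}, Gaiotto, Moore, and Neitzke proposed to run this relationship backwards. Starting from the trajectories alone, one should be able to solve a system of integral equations and recover the solution of Hitchin's equations itself. The resulting expression is built from discontinuous data, and its smoothness should come from a ``2d-4d'' wall-crossing formula.

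In this paper we prove that this method works in rank two. We do so on closed surfaces, where the walls are dense, and we impose no genericity condition on the periods. We also find an integral equation that applies to differentials with multiple zeros, which are excluded from the original proposal. This gives an exact formula for harmonic maps far out along every ray of quadratic differentials.

\subsection{Basic setup}

Let $(E,\Phi)$ be an $\SL_2(\CC)$-Higgs bundle on a compact Riemann surface~$S$, and assume that $\phi=-\det\Phi$ is not identically zero. A Hermitian metric $h$ on~$E$ of determinant one is \emph{harmonic} if $F_h+[\Phi,\Phi^{*_h}]=0$. Let $\Sigma\to S$ be the smooth double cover on which $\lambda=\sqrt\phi$ is defined, and let $\sigma$ be its involution. The surfaces $S$ and~$\Sigma$ carry flat metrics with cone points over the zeros of~$\phi$.

By a \emph{segment} we mean an oriented straight segment on~$\Sigma$ which starts over a zero and has no cone point in its interior. It is a \emph{saddle connection} if it ends over a zero. If it ends over some other point $z\in S$, it is a \emph{soliton} at~$z$. For a segment $a$ of length~$|a|$, we put
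\[
Z_a=2\int_a\lambda,\qquad \ell_a=\RR_{>0}\cdot Z_a,\qquad \Xsf_a(\zeta)=\exp\left(-Z_a/\zeta-\zeta\overline{Z}_a\right).
\]
A ray in~$\CC^*$ is \emph{active} if it equals $\ell_s$ for a saddle connection~$s$. A point $z$ with $\phi(z)\ne0$ is \emph{general} if none of its solitons has an active ray. The remaining points lie on countably many straight lines, so a continuous function is determined by its values at general points.

In Section~\ref{sec:nonlinear} we write down a nonlinear integral equation with one unknown function for each saddle connection. When the saddle connections are long, this equation is solved by iteration. Its solution corrects $\Xsf_a$ to a function $X_a$ on~$\ell_a$, for every soliton~$a$.

\subsection{Harmonic maps to the hyperbolic plane}

An $\SL_2(\RR)$-Higgs bundle has the form
\[
E=\Lambda\oplus\Lambda^{-1},\qquad\Phi=\begin{pmatrix}0&\Phi_+\\ \Phi_-&0\end{pmatrix},\qquad\phi=\Phi_+\Phi_-.
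\]
If $\Phi_\pm$ vanishes to order $k_\pm$ at a zero $p$ of~$\phi$, put
\begin{equation}\label{eq:Nj}
N=k_++k_-+2,\qquad j=k_-+1,\qquad T_p=2\cos(\pi j/N).
\end{equation}
A diagonal metric $h$ is determined by the function $u$ with $e^{2u}=|\Phi_-|_h/|\Phi_+|_h$. It is harmonic precisely when, in the flat metric,
\begin{equation}\label{eq:sinh}
\Delta u=8\sinh2u,\qquad u=-(1-2j/N)\log r+O(1)\ \text{ near each zero},
\end{equation}
where $r$ is the distance to the zeros.

\begin{theorem}\label{thm:real}
For every $k$ there is a constant $L_0$ with the following property. Consider an $\SL_2(\RR)$-Higgs bundle on a compact Riemann surface such that $\phi\ne0$, the zeros of $\phi$ have order at most~$k$, and all saddle connections have length at least~$L_0$. Then at every general point~$z$, the solution of~\eqref{eq:sinh} is given by the absolutely convergent series
\begin{equation}\label{eq:scalar}
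e^{u(z)}=1+\sum_{n\ge1}\frac1{(2\pi)^n}\sum_{a_1,\dots,a_n}\int_{\ell_{a_1}\times\dots\times\ell_{a_n}}\ \prod_{i=1}^{n-1}\frac{\zeta_{i+1}}{\zeta_i+\zeta_{i+1}}\ \prod_{i=1}^nX_{a_i}(\zeta_i)\frac{d\zeta_i}{\zeta_i},
\end{equation}
where the $a_i$ run over the solitons ending at a fixed preimage of~$z$ in~$\Sigma$.
\end{theorem}

The constant $L_0$ does not depend on the surface. Replacing $\Phi$ by $R\Phi$ multiplies all lengths by~$R$, so the theorem applies to every $\SL_2(\RR)$-Higgs bundle with $\phi\ne0$ once $R$ is large. When $\Phi_-=1$, it computes the energy density of a harmonic diffeomorphism between closed hyperbolic surfaces from its Hopf differential.

To first approximation one has $X_a\approx T_p\Xsf_a$, where $p$ is the starting point of~$a$. The terms with $n=1$ then become $T_pK_0(4|a|)/\pi$, with one Bessel function for each zero visible from~$z$. The set of visible zeros jumps along a dense set of lines, and Theorem~\ref{thm:real} implies that all of these jumps cancel in the full series.

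\subsection{The proposal of Gaiotto, Moore, and Neitzke}

Now suppose that $\phi$ has simple zeros. The input for the construction is then a \emph{limiting configuration}: a flat $\mathrm{SU}(2)$-bundle $V$ on the complement of the zeros, split into two lines indexed by the sheets of~$\Sigma$. Each soliton $a$ at~$z$ determines a nilpotent endomorphism $\epsilon_a$ of~$V_z$. We define $H(z)$ by
\begin{equation}\label{eq:matrix}
H(z)^{-1}=1-\sum_{n\ge1}\frac1{(2\pi i)^n}\sum_{a_1,\dots,a_n}\epsilon_{a_1}\cdots\epsilon_{a_n}\int_{\ell_{a_1}\times\dots\times\ell_{a_n}}\ \prod_{l=1}^{n-1}\frac{\zeta_{l+1}}{\zeta_l-\zeta_{l+1}}\ \prod_{l=1}^nX_{a_l}(\zeta_l)\frac{d\zeta_l}{\zeta_l},
\end{equation}
where the sum is over solitons at~$z$ whose endpoints alternate between the two sheets.

\begin{theorem}\label{thm:simple}
There is an absolute constant $L_0$ with the following property. Let $\phi$ be a holomorphic quadratic differential with simple zeros on a compact Riemann surface of genus at least two, and suppose that all saddle connections have length at least~$L_0$. Then for every limiting configuration, the series~\eqref{eq:matrix} converges absolutely and defines the harmonic metric of an $\SL_2(\CC)$-Higgs bundle on~$S$ with $-\det\Phi=\phi$. Every such Higgs bundle arises in this way.
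\end{theorem}

In Appendix~\ref{app} we show that for simple zeros our nonlinear equation reduces to the thermodynamic Bethe ansatz equation of~\cite{GMN1,GMN3}. The construction also produces smooth solutions on noncompact surfaces with complete flat metric (Theorem~\ref{thm:main}). This includes the complete meromorphic differentials considered in~\cite{GMN3,Allegretti}. We do not treat short saddle connections, or Higgs bundles with multiple zeros that are not real.

\subsection{Method and related work}

The usual integral equation for quadratic differentials involves the BPS invariants, and so it requires a classification of finite-length trajectories. We instead attach to each zero a function with values in $\mathbb{P}^1$ and impose one equation for each oriented saddle connection. Cylinders, non-generic directions, and multiple zeros then need no separate treatment. On a ball in the universal cover there are only finitely many walls, and the wall-crossing formula reduces to a telescoping sum and an identity between $2\times2$ matrices. Our estimates are uniform in the ball, and they remain valid arbitrarily close to the zeros.

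The linear Riemann-Hilbert problem that we use goes back to Cecotti and Vafa~\cite{CecottiVafa} and Dubrovin~\cite{Dubrovin}. Its coupling to saddle connections is due to~\cite{GMN3}. For a single zero in the plane, \eqref{eq:scalar} gives the Painlev\'e~III solution of McCoy, Tracy, and Wu~\cite{MTW}, whose connection formula we use in one step. The integral equation for Fock-Goncharov coordinates was tested numerically by Dumas and Neitzke~\cite{DumasNeitzke} and studied for parabolic Higgs bundles by Holdt~\cite{Holdt}. Heller, Heller, and Traizet~\cite{HHT} construct solutions by loop group methods on a four-punctured sphere with small weights. On closed surfaces, the abelianization of a single local system and its wall-crossing are studied by Fenyes~\cite{Fenyes} and by Horn and M\"oller~\cite{HornMoller}.

\section{Quadratic differentials and limiting configurations}

In this section, we fix our geometric setting and prove the counting estimate on which all later bounds rest.

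\subsection{Flat geometry}

From now on $S$ is any connected Riemann surface, and $\phi$ is a holomorphic quadratic differential whose flat metric is complete. We assume that the zeros have order at most~$k$ and that the saddle connections have length at least~$L$. The letter $C$ denotes constants depending only on~$k$, and $L$ is always taken to be large in terms of~$k$. We write $S^\circ$ and $\Sigma^\circ$ for the complements of the cone points.

All of our constructions will be invariant under deck transformations. Until Section~\ref{sec:completing}, we therefore replace $S$ by its universal cover. Then $S$ is a CAT(0) space, and distinct zeros are at distance at least~$L$.

For a saddle connection~$s$, let $s^*$ be $\sigma s$ with its orientation reversed. Thus $s$ and $s^*$ start at opposite ends of the same arc in~$S$, and $Z_{s^*}=Z_s=-Z_{\sigma s}$.

\begin{lemma}\label{lem:count}
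The sum of $e^{-|s|}$ over the saddle connections meeting a given straight path~$\gamma$ is at most $Ce^{-L}(1+|\gamma|)$. The sum of $e^{-|a|}$ over the solitons at a point with $|a|\ge L/2$ is at most $Ce^{-L/2}$. The shorter solitons at that point, if any, form a single pair $a,\sigma a$.
\end{lemma}

\begin{proof}
A ball of radius $R\le L/3$ contains at most one zero, so its area lies between $\pi R^2$ and $CR^2$. Hence each point of a maximal $L/20$-separated set has at most $C$ others within distance~$L/5$. Following geodesics, we see that a ball of any radius $R$ contains at most $C^{1+R/L}$ zeros. The image of a segment in~$S$ is determined by its endpoints. For $n\geq1$, there are therefore at most $C^n(1+|\gamma|)$ saddle connections of length at most $nL$ meeting~$\gamma$, and at most $C^n$ solitons of length at most $nL$ at a given point. The two bounds follow by summing geometric series. The last statement holds because the zeros are $L$-separated.
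\end{proof}

\subsection{Limiting configurations}

\begin{definition}
A \emph{limiting configuration} is a flat $\mathrm{SU}(2)$-bundle $V$ on~$S^\circ$ together with:
\begin{enumerate}
\item a parallel orthogonal splitting $V_z=\cL_y\oplus\cL_{\sigma y}$, where $y,\sigma y\in\Sigma^\circ$ lie over~$z$;
\item for each zero $p$, of order $N-2$, an integer $0<j<N$ and a parallel section $J$ of $\mathrm{SU}(V)$ near~$p$ which exchanges the two lines, such that the counterclockwise holonomy around~$p$ is~$J^{2j-N}$.
\end{enumerate}
\end{definition}

Note that $J^2=-1$. We let $\Phi$ act on $\cL_y$ by~$\lambda$, and we write
\[
\nabla^0_\zeta=d+\zeta^{-1}\Phi+\zeta\Phi^\dagger
\]
for the resulting family of flat connections on~$V$. We consider only the following two types.
\begin{enumerate}
\item[(R)] Given an $\SL_2(\RR)$-Higgs bundle, let $V$ be $E|_{S^\circ}$ with the diagonal metric $u=0$. Take $J=\diag(-i,i)$ and $j$ as in~\eqref{eq:Nj}. A parallel frame is obtained by multiplying dual holomorphic frames of $\Lambda^{\pm1}$ by $(\Phi_+/\Phi_-)^{\pm1/4}$. The holonomy is therefore $J^{k_--k_+}=J^{2j-N}$, as required.
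\item[(S)] If all zeros are simple, let $V$ be any flat bundle with a splitting as in~(1). Take $j=1$, and let $J$ be the inverse of the holonomy.
\end{enumerate}
In both cases we put $\omega=e^{2\pi ij/N}$, $\mu=2i\sin(\pi j/N)$, and $T_p=2\cos(\pi j/N)$ at each zero.

Let $a$ be a soliton ending at~$y$. We define $\epsilon_a$ by transporting $J$ along~$a$ and then composing with the orthogonal projection onto~$\cL_y$. Thus $\epsilon_a$ has norm one, its kernel and image are~$\cL_y$, and $\epsilon_a^\dagger=-\epsilon_{\sigma a}$. For a saddle connection~$s$, choose initial parts $a\subset s$ and $a^*\subset s^*$ ending over the same point, and put
\[
U_s=-\tr(\epsilon_a\epsilon_{a^*}).
\]
Equivalently, $\epsilon_a=U_s\epsilon_{\sigma a^*}$. We have $|U_s|=1$ and $U_s=U_{s^*}=\overline{U}_{\sigma s}$. In type~(R), $U_s=1$.

\subsection{Directions at a zero}

For a zero~$p$, let $C_p$ be the union of the punctured tangent cones of~$\Sigma$ at the points over~$p$. Integrating $\lambda$ gives a covering $\zeta:C_p\to\CC^*$ of degree~$N$, and we can identify
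\[
C_p=\{(w,\zeta)\in(\CC^*)^2:w^N=\zeta^2\},\qquad\sigma(w,\zeta)=(w,-\zeta).
\]
The coordinate $w$ is unique up to a constant factor, which will play no role. The curve $C_p$ has one component if $N$ is odd and two if $N$ is even.

A \emph{direction} at~$p$ is a ray in~$C_p$. We write $e^{i\theta}v$ for the direction obtained by rotating $v$ counterclockwise through the angle $\theta\in\RR$, and we abbreviate $e^{i\pi/2}v$ to~$iv$. The map $\rho=\sigma\circ e^{i\pi}$ is given by $\rho(w,\zeta)=(e^{2\pi i/N}w,\zeta)$. It cyclically permutes the $N$ directions over a given ray. A segment used as a subscript on a quantity attached to directions stands for its initial direction.

\section{The nonlinear integral equation}\label{sec:nonlinear}

In this section, we formulate and solve the equation that determines the functions~$X_a$.

\subsection{Cauchy integrals}

Rays are oriented outward. Superscripts $-$ and $+$ denote boundary values from the clockwise and counterclockwise sides. For a function $f$ on a ray~$\ell$, put
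\[
\cK[f](\zeta)=\frac1{4\pi i}\int_\ell\frac{\zeta'+\zeta}{\zeta'-\zeta}\,f(\zeta')\frac{d\zeta'}{\zeta'}.
\]
Then $\cK[f]^+-\cK[f]^-=f$ on~$\ell$, and $\cK[f](\infty)=-\cK[f](0)$. If $f$ is a function on a direction at~$p$, then $\cK[f]$ is taken along the image ray in~$\CC^*$. We write $\widetilde\cK[f]$ for the same integral formed on the relevant component of~$C_p$ with its coordinate $\zeta^{1/d}$, where $d$ is the degree of the component. It is extended by zero to the other component, if there is one.

We regard functions on a ray as functions of $t=\log|\zeta|$. Put $\kappa=1/(2k+4)$. Let $\cH$ be the space of holomorphic functions on the strip $|\operatorname{Im}t|<1/2$ for which $\cosh(\kappa t)f$ is bounded in the Sobolev space $H^1$ of the horizontal lines. Then $\cB=\cH\oplus\CC\oplus\CC\tanh t$ is a Banach algebra for a suitable norm, and $\cH$ is the ideal of functions vanishing at both ends. On $\ell_a$ we have $\Xsf_a=e^{-4|a|\cosh t}$, so
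\begin{equation}\label{eq:sf}
\|\Xsf_a\|_\cH\le Ce^{-3|a|}\qquad\text{for }|a|\ge1.
\end{equation}

\begin{lemma}\label{lem:cauchy}
For $0<\beta<1$, convolution with $e^{\beta t}/(e^{t+i\theta}-1)$ is bounded on $L^2(\RR)$, uniformly in $0<\theta<2\pi$. For $\theta=\pi$ its norm is $\pi/\sin\pi\beta$. The restrictions of $\cK[f]$ and $\widetilde\cK[f]$ to any ray, from either side, define operators $\cH\to\cB$ of norm at most~$C$.
\end{lemma}

\begin{proof}
By Euler's beta integral, the Fourier transform of the kernel has modulus
\[
\pi e^{\nu(\theta-\pi)}/|\sin\pi(\beta+i\nu)|,\qquad\nu\in\RR.
\]
This proves the first two statements and gives strong limits at $\theta=0$ and~$2\pi$. Up to constant factors, $e^{-\kappa t}(\cK[f]-\cK[f](0))$ and $e^{\kappa t}(\cK[f]-\cK[f](\infty))$ are obtained from $e^{-\kappa t}f$ and $e^{\kappa t}f$ by such convolutions, reflected in~$t$, with $\beta=\kappa$ and $\beta=1-\kappa$. Convolution commutes with differentiation and acts on each horizontal line separately. This proves the claim for~$\cK$. For $\widetilde\cK$, we rescale $t$ and replace $\kappa$ by $d\kappa\le1/2$.
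\end{proof}

The proof shows that the same bounds hold for functions defined on the real line only.

\subsection{Functions attached to the zeros}

Our unknown is a family $\delta=(\delta_s)$ of elements of~$\cH$, indexed by the saddle connections, with
\[
\|\delta\|=\sup_se^{|s|}\|\delta_s\|_\cH<1.
\]
In type~(R) we also require $\delta_{\sigma s}=\delta_s$. We view $\delta_s$ as a function on the initial direction of~$s$. For each zero~$p$, we define a function on~$C_p$ by
\begin{equation}\label{eq:xi}
\xi=w^j\exp\sum_{s\text{ starting over }p}\widetilde\cK[\delta_s].
\end{equation}
Boundary values of this and similar sums are taken term by term. To any direction $v$ we attach four functions of~$t$,
\[
\xi_1=\xi^-|_v,\qquad\xi_2=\xi^+|_v,\qquad\xi_3=\xi^-|_{\rho v},\qquad\xi_4=\xi^+|_{\rho^{-1}v},
\]
and we write $\xi_{lm}=\xi_l-\xi_m$. By Lemmas~\ref{lem:count} and~\ref{lem:cauchy}, the ratios $\xi_1:\xi_2:\xi_3:\xi_4$ differ from $1:1:\omega:\omega^{-1}$ by elements of~$\cH$ of norm at most $Ce^{-L}$. When $N$ is even, the differences vanish at both ends because $\delta_{\sigma s}=\delta_s$. We define
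\[
F_v=\frac{\xi_{13}\xi_{24}}{\xi_{14}\xi_{23}},\qquad
\tau_v=\frac{\mu\,\xi_1\xi_{43}}{\xi_{13}\xi_{14}},\qquad
c^L_v=\log\frac{\xi_1\xi_{23}^2}{\xi_2\xi_{13}^2},\qquad
c^R_v=\log\frac{\xi_1\xi_{24}^2}{\xi_2\xi_{14}^2},
\]
and on $C_p$ we define
\[
n=\log\frac{(\xi-\xi\circ\rho^{-1})^2}{\mu^2\,\xi\cdot(\xi\circ\rho^{-1})}.
\]
All of these logarithms are taken near~$1$. The functions $\tau_v-T_p$ and $n_v^\pm=n^\pm|_v$ lie in~$\cH$ and have norm at most $Ce^{-L}$. The functions $\log F_v$, $c_v^L$, and $c_v^R$ vanish unless $v$ is the initial direction of a saddle connection~$s$, in which case their norms are at most $C\|\delta_s\|_\cH$. Directly from the definitions,
\begin{equation}\label{eq:jumps}
c^R_v-c^L_v=2\log F_v,\qquad n^+_v-n^-_v=c^R_v+c^L_{\rho^{-1}v}.
\end{equation}

Next we define functions of $\zeta\in\CC^*$. For a direction~$v$, put
\begin{gather*}
A_v=\sum_{-\pi/2\le\theta<0}\cK[c^L_{e^{i\theta}v}]+\tfrac12\cK[c^L_v+c^R_v]+\sum_{0<\theta<\pi/2}\cK[c^R_{e^{i\theta}v}]-\cK[n^-_{iv}],\\
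M_v=\exp(A_v-A_{\sigma v}),\qquad B_v=\exp\left(\cK[\log F_v]-\cK[\log F_{\sigma v}]\right).
\end{gather*}
Set $M_v^L=M_vB_v^{-1}$ and $M_v^R=M_vB_v$. By~\eqref{eq:jumps}, these jump by the factors $\exp c^L_v$ and $\exp c^R_v$ on the ray of~$v$. Finally, for a piecewise straight path $\gamma$ on~$\Sigma$, put
\[
g_\gamma=\exp\Big(-\sum_s(s\cdot\gamma)\,\cK[\log F_s]\Big).
\]
Here $s\cdot\gamma$ counts transverse interior crossings, with sign $+1$ when $\gamma$ passes from the right of~$s$ to its left. On any ray, Lemmas~\ref{lem:count} and~\ref{lem:cauchy} give
\begin{equation}\label{eq:Mg}
\|\log M_v\|_\cB\le Ce^{-L},\qquad\|\log g_\gamma\|_\cB\le Ce^{-L}(1+|\gamma|)\quad\text{for straight }\gamma.
\end{equation}

The next lemma describes how $M_v$ changes as $v$ rotates.

\begin{lemma}\label{lem:rotation}
Suppose that only finitely many $\delta_s$ are nonzero. Let $v'=e^{i\theta}v$ with $0<\theta\le\pi$, and let $B$ be the product of the $B_s$ over the saddle connections leaving strictly between $v$ and~$v'$. Then
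\[
M^R_{v'}=M^L_vB^{-2}e^\chi,
\]
where $\chi$ equals $n$ on the sector from $iv$ to $iv'$, equals $-n$ on the image of this sector under~$\sigma$, and vanishes on the rest of~$\CC^*$. In particular, for $\theta=\pi$ we have, on either side of the ray of~$v$,
\begin{equation}\label{eq:halfturn}
M^L_vM^R_{\rho v}B^{-2}=\exp n_{\rho v}.
\end{equation}
\end{lemma}

\begin{proof}
The formula is compatible with composing rotations, so assume $\theta<\pi/2$. In $\log(M^R_{v'}/M^L_v)$, the directions between $v$ and~$v'$ and their images under~$\sigma$ contribute $-2\log B$, by~\eqref{eq:jumps}. The integrals along rays in the sector from $iv$ to~$iv'$ add up to
\[
\cK[n^-_{iv}]+\sum_{iv\le x<iv'}\cK[c^R_x+c^L_{\rho^{-1}x}]-\cK[n^-_{iv'}].
\]
By~\eqref{eq:jumps} and Cauchy's formula, this equals $n$ inside the sector and zero outside. The opposite sector is treated in the same way. For~\eqref{eq:halfturn}, note that $v'=\sigma\rho v$ and $M^R_{\sigma x}=1/M^R_x$.
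\end{proof}

\subsection{The equation}

For a saddle connection~$s$, consider the function
\[
Q_s=U_s\,\Xsf_s\,M_s^-M_{s^*}^-\,g_s\,g_{s^*}
\]
on~$\ell_s$. It satisfies $Q_s=Q_{s^*}$. Our integral equation is the following condition on~$\delta$:
\begin{equation}\label{eq:main}
\frac{\xi_{21}\,\xi_{13}}{\mu\,\xi_1\,\xi_{23}}=Q_s\,\tau_{s^*}\qquad\text{for every saddle connection }s.
\end{equation}
The left side is formed at the initial direction of~$s$. Multiplying both sides by~$\tau_s$, we obtain
\begin{equation}\label{eq:F}
F_s=1+Q_s\tau_s\tau_{s^*}=F_{s^*}.
\end{equation}

The following picture motivates these formulas, although the proofs do not use it. The function $\xi$ records the line of flat sections that decay along a trajectory leaving~$p$. When this trajectory sweeps past another zero, the line jumps from $\xi_1$ to~$\xi_2$. The same four lines are visible from the two ends of the saddle connection, and $F_s$ is their cross ratio.

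\begin{proposition}\label{prop:nonlinear}
Equation~\eqref{eq:main} has a unique solution with $\|\delta\|<1$. It is the limit of the iterates of zero under the map
\[
\mathcal F(\delta)_s=\log\left(1+\mu\,Q_s\tau_{s^*}\,\xi_{23}/\xi_{13}\right).
\]
For this solution, each of the families $F$, $\tau$, $M$, and $g$ satisfies $f_{\sigma x}(-1/\bar\zeta)=\overline{f_x(\zeta)}$.
\end{proposition}

\begin{proof}
Since $\xi_2/\xi_1=e^{\delta_s}$, equation~\eqref{eq:main} says that $\delta=\mathcal F(\delta)$. By \eqref{eq:sf} and~\eqref{eq:Mg}, we have $\|\mathcal F(\delta)_s\|_\cH\le Ce^{-2|s|}$. In type~(R), the symmetry $\zeta\mapsto-\zeta$ shows that $\mathcal F$ preserves the condition $\delta_{\sigma s}=\delta_s$. Thus $\mathcal F$ is a holomorphic map from the unit ball to the ball of radius $Ce^{-L}$. By the Cauchy estimates, it is a contraction of the ball of radius~$1/2$. This proves existence and uniqueness.

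Let $\iota(w,\zeta)=(1/\bar w,-1/\bar\zeta)$. This involution commutes with~$\rho$ and preserves the two sides of each ray. Our Cauchy integrals commute with the operation $f\mapsto\overline{f\circ\iota}$. Hence replacing $\delta$ by $-\overline{\delta\circ\iota}$ replaces $\xi$ by $1/\overline{\xi\circ\iota}$. The expressions defining $F$, $\tau$, $c^L$, $c^R$, $n$, and the left side of~\eqref{eq:main} are unchanged by the substitution $\xi\mapsto1/\xi$, $\mu\mapsto-\mu=\bar\mu$. The factors $U_s$ and $\Xsf_s$ satisfy the stated reality condition. So $-\overline{\delta\circ\iota}$ is another solution, and by uniqueness it equals~$\delta$.
\end{proof}

From now on $\delta$ is this solution. For a soliton $a$ from~$p$ to a general point, we define
\begin{equation}\label{eq:X}
X_a=\tau_a\,M_a\,g_a^2\,\Xsf_a\qquad\text{on }\ell_a.
\end{equation}
These are the functions appearing in the introduction. They satisfy the same reality condition, and
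\begin{equation}\label{eq:Xbound}
\|X_a/\Xsf_a-T_p\|_\cB\le Ce^{-L}e^{|a|/2}.
\end{equation}
In type~(R) we also have $X_{\sigma a}(-\zeta)=X_a(\zeta)$.

By~\eqref{eq:F} we have $B_s=B_{s^*}$ and $g_{\sigma\gamma}=g_\gamma^{-1}$. A crossing of $s$ from right to left contributes the factor $B_s^{-1}$ to~$g_\gamma$, once both orientations of~$s$ are counted. The reality condition gives $g_\gamma(0)=g_\gamma(\infty)^{-1}>0$.

For paths $\gamma$ between general points, multiply the parallel transport of~$\cL$ by~$g_\gamma(0)$. This defines a flat $\SL_2(\CC)$-bundle $V'$ on~$S^\circ$, again split into two lines and equipped with the Higgs field~$\Phi$. Its fibers at general points are those of~$V$. In type~(R) we have $g_\gamma(0)=1$, so that $V'=V$.

\subsection{Truncation}

Let $K\subset S$ be an open ball of radius at least~$L$. Since $K$ is convex, we can repeat the whole construction on~$K$ using only the zeros that it contains. This amounts to setting $\mathcal F(\delta)_s=0$ when $s$ does not lie over~$K$. We call the result the \emph{truncated data}. They satisfy all of the identities and estimates above, with the same constants.

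\begin{lemma}\label{lem:truncation}
As $K$ increases to~$S$, the truncated versions of each $\delta_s$, $g_\gamma$, and $X_a/\Xsf_a$ converge to the untruncated ones.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:count} and dominated convergence, all of the functions above are continuous with respect to coordinatewise convergence of~$\delta$ in the unit ball. Each iterate of zero therefore converges coordinatewise as $K$ increases. The contraction constant is independent of~$K$, so the fixed points converge as well.
\end{proof}

The same argument shows that the solution depends continuously on the numbers~$U_s$.

\section{The linear Riemann-Hilbert problem}

In this section, we prove that the series in the introduction converge, even near the zeros, where the jumps are not small.

\subsection{Convergence}

Fix a general point~$z$, and let $r$ be its distance to the zeros. Consider the equation
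\begin{equation}\label{eq:linear}
\Psi(\zeta)=1+\sum_a\frac1{2\pi i}\int_{\ell_a}\frac{\zeta}{\zeta'-\zeta}\,\Psi(\zeta')X_a(\zeta')\epsilon_a\,\frac{d\zeta'}{\zeta'}
\end{equation}
for a function $\Psi=\Psi_z$ with values in $\operatorname{End}V_z$, the sum being over all solitons at~$z$. We have $\epsilon_b\epsilon_a=0$ when $a$ and $b$ end on the same sheet. Distinct solitons have distinct rays, since otherwise they would combine to give a saddle connection through~$z$. Iterating~\eqref{eq:linear} and setting $\zeta=\infty$ gives the right side of~\eqref{eq:matrix}. Put $\beta=\frac12-\kappa$.

\begin{proposition}\label{prop:linear}
The iteration of~\eqref{eq:linear} converges, and the series~\eqref{eq:matrix} converges absolutely. We have
\begin{equation}\label{eq:growth}
|\Psi(\infty)-1|\le C(1+r^{-2\beta})\sum_ae^{-|a|},
\end{equation}
and $\Psi$ is bounded on~$\CC^*$, uniformly for $r$ bounded below. The same holds for the truncated data, and the truncated values of $\Psi(\infty)$ converge as $K$ increases to~$S$.
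\end{proposition}

\begin{proof}
Put $R_a=e^{-2|a|\cosh t}$ and $\varphi_a=R_ae^{-\beta t}\,\Psi\epsilon_a|_{\ell_a}$. Then~\eqref{eq:linear} becomes
\begin{equation}\label{eq:blocks}
\varphi_a=R_ae^{-\beta t}\epsilon_a+\sum_bR_a\,\mathcal C_{ab}\big[(X_b/R_b)\varphi_b\big]\,\epsilon_a.
\end{equation}
Here $b$ ends on the other sheet from~$a$, and $2\pi i\,\mathcal C_{ab}$ is a reflected convolution from Lemma~\ref{lem:cauchy}. We use the norm $\|\varphi\|_{L^2}+\eta\|\varphi'\|_{L^2}$ on the real line, with $\eta>0$ small. By~\eqref{eq:Xbound}, multiplication by $R_a$ or by $X_a/R_a$ has norm at most $Ce^{-|a|}$. So the $(a,b)$ block in~\eqref{eq:blocks} has norm at most $Ce^{-|a|-|b|}$. By Lemma~\ref{lem:count}, the norms of all blocks involving a soliton of length at least~$L/2$ add up to at most $Ce^{-L/2}$.

There remain at most two blocks, exchanging solitons $a$ and~$\sigma a$ with $|a|<L/2$. Their rays are opposite, so $\|\mathcal C_{a,\sigma a}\|\leq1/(2\sin\pi\beta)$. Moreover $R_a\le1$, and $R_a'$ is bounded independently of~$|a|$. Since $|T_p|\le2\cos2\pi\kappa$, these blocks have norm at most
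\[
\frac{\cos2\pi\kappa}{\cos\pi\kappa}+C\eta+Ce^{-L/2}.
\]
Choose $\eta$ small and then $L$ large. The matrix of block norms is then a contraction of~$\ell^1$, uniformly in~$z$. Hence the Neumann series converges absolutely.

The functions $R_ae^{-\beta t}$ and $e^{\beta t}X_a/R_a$ have norm at most $C(1+|a|^{-\beta})e^{-|a|}$. The densities in~\eqref{eq:linear} are $\varphi_ae^{\beta t}X_a/R_a$, so~\eqref{eq:growth} follows from the Cauchy-Schwarz inequality. For $r$ bounded below, the $H^1$ norms of these densities with weight $\cosh\kappa t$ have bounded sum. Lemma~\ref{lem:cauchy} then bounds~$\Psi$. The last statement follows from Lemma~\ref{lem:truncation} and dominated convergence.
\end{proof}

\subsection{Symmetries}

\begin{lemma}\label{lem:hermitian}
The endomorphism $\Psi(\infty)$ has determinant one, and its inverse $H(z)$ is Hermitian. In type~\textup{(R)} we have $H=\diag(e^{-u},e^u)$ whenever $H$ is positive, with $e^u$ given by~\eqref{eq:scalar}.
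\end{lemma}

\begin{proof}
By Proposition~\ref{prop:linear} we may use the truncated data. Then $\Psi$ is a bounded solution of the Riemann-Hilbert problem
\[
\Psi^+=\Psi^-(1+X_a\epsilon_a)\ \text{ on }\ell_a,\qquad\Psi(0)=1,
\]
which has finitely many rays. By Liouville's theorem $\det\Psi=1$, and any bounded function with the same jumps is a constant left multiple of~$\Psi$. The reality condition shows that $(\Psi(-1/\bar\zeta)^\dagger)^{-1}$ is such a function. Comparing values at $0$ and~$\infty$ gives $\Psi(\infty)^\dagger=\Psi(\infty)$.

In type~(R), the same reasoning gives $J\Psi(-\zeta)J^{-1}=\Psi(\zeta)$, so $H$ is diagonal. An alternating product $\epsilon_{a_1}\cdots\epsilon_{a_n}$ equals $J^n$ followed by the projection to an eigenline of~$\Phi$. Its upper left entry is $(-i)^n/2$. Now apply $\sigma$ and $\zeta\mapsto-\zeta$ to those factors of~\eqref{eq:matrix} that end on one of the two sheets. The upper left entry becomes~\eqref{eq:scalar}.
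\end{proof}

\section{The 2d-4d wall-crossing formula}\label{sec:wall}

In this section, we show that $H$ is smooth across walls and deduce that it is harmonic. We work throughout with the truncated data on a ball~$K$. There are then finitely many saddle connections, and the non-general points lie on finitely many straight arcs.

\subsection{Solitons near a wall}

Fix any point $z_0\in K\cap S^\circ$. Around each ray $\ell$ of a soliton at~$z_0$, choose a narrow sector~$\Delta_\ell$. We take these sectors to be disjoint and to contain no active ray other than~$\ell$. Boundary values on $\ell$ are continued holomorphically to~$\Delta_\ell$. Let $D$ be a sufficiently small disk around~$z_0$, and let $z\in D$ be general.

As $z$ tends to~$z_0$, a soliton at~$z$ tends to the geodesic from its starting point to~$z_0$. This geodesic consists of parallel saddle connections followed by a soliton at~$z_0$. At each intermediate zero it makes an angle~$\pi$ on the side where $z$ lies. Conversely, every such geodesic is a limit of solitons.

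We can state this in terms of directions. Let $a_0$ be a soliton at~$z_0$ with ray~$\ell$ and initial direction~$v$, and let $y$ be the preimage of~$z$ near its endpoint. Suppose that $y$ lies to the left of the line through~$a_0$. Then the solitons ending at~$y$ with ray in~$\Delta_\ell$ form a chain $a_1,\dots,a_q$, where $a_i$ leaves its zero just to the left of a direction $v_i$ over~$\ell$, and $v_1=v$. If a saddle connection $s^*$ leaves in the direction~$\rho v_i$, then $v_{i+1}$ is the initial direction of~$s$. Otherwise the chain ends. If $y$ lies to the right, the same holds with left replaced by right and $\rho$ by~$\rho^{-1}$. When $\ell$ is not active the two cases agree, and they also cover points on the line itself.

Let $\bullet\in\{L,R\}$ be the side on which $y$ lies. On $\Delta_\ell$ we define
\[
P_{a_i}=\tau_{v_i}\,(M^\bullet_{v_i})^-\,g_{a_i}^2\,\Xsf_{a_i}\,\epsilon_{a_i}.
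\]

\begin{lemma}\label{lem:telescope}
The sum $\sum_{i=1}^qX_{a_i}\epsilon_{a_i}$ equals $P_{a_1}/F_v$ if $y$ lies to the left, and it equals $P_{a_1}$ if $y$ lies to the right.
\end{lemma}

\begin{proof}
Write
\[
[x,x']_\xi=\frac1{\xi-x}-\frac1{\xi-x'},\qquad m^\pm=\mu\,\xi^\pm|_v\,(M_v^\bullet)^\pm\,g_{a_1}^2\,\Xsf_{a_1}\,\epsilon_{a_1}.
\]
Suppose first that $y$ lies to the left. By Lemma~\ref{lem:rotation}, $M_{a_1}=(M^L_v)^+$ on~$\ell_{a_1}$. Using also the jump of~$M_v^L$, we find
\[
X_{a_1}\epsilon_{a_1}=m^+\big[\xi^+|_{\rho^{-1}v},\,\xi^+|_{\rho v}\big]_{\xi^+|_v},\qquad
P_{a_1}/F_v=m^+\big[\xi^+|_{\rho^{-1}v},\,\xi^-|_{\rho v}\big]_{\xi^+|_v}.
\]
If $q=1$, then $\xi$ does not jump on~$\rho v$, and these expressions agree. Otherwise, let $s^*$ be the saddle connection leaving along~$\rho v$. For the rest of the proof, $\xi_1,\dots,\xi_4$ refer to~$s^*$. By induction on~$q$, it suffices to prove that
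\begin{equation}\label{eq:left}
P_{a_2}/F_s=m^+[\xi_2,\xi_1]_{\xi_4}.
\end{equation}
The soliton $a_2$ runs along~$s$, passes the zero on the left, and then runs along~$a_1$. As it passes the zero, it crosses from left to right the saddle connections that occur in the product $B$ of~\eqref{eq:halfturn}. Therefore
\[
g_{a_2}=g_sBg_{a_1},\qquad\Xsf_{a_2}\epsilon_{a_2}=U_s\Xsf_s\Xsf_{a_1}\epsilon_{a_1}.
\]
By~\eqref{eq:halfturn} and the jump of $M^R_{s^*}$, we have
\[
\frac{B^2}{(M^L_v)^+}=(M^R_{s^*})^+\frac{\mu^2\xi_2\xi_4}{\xi_{24}^2}=(M^R_{s^*})^-\frac{\mu^2\xi_1\xi_4}{\xi_{14}^2}.
\]
Since $M^L_sM^R_{s^*}=M_sM_{s^*}$ and $g_s=g_{s^*}$, it follows that $P_{a_2}=m^+Q_s\tau_s\,\mu\xi_1/\xi_{14}^2$. Equation~\eqref{eq:main} for~$s^*$ and the identity $F_s=F_{s^*}$ now give
\[
\frac{P_{a_2}}{F_s}=m^+\,\frac{\xi_{21}\xi_{13}}{\xi_{23}\xi_{14}^2}\cdot\frac{\xi_{14}\xi_{23}}{\xi_{13}\xi_{24}}=m^+\frac{\xi_{21}}{\xi_{14}\xi_{24}},
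\]
which is~\eqref{eq:left}.

If $y$ lies to the right, then
\[
X_{a_1}\epsilon_{a_1}=m^-\big[\xi^-|_{\rho^{-1}v},\,\xi^-|_{\rho v}\big]_{\xi^-|_v},\qquad
P_{a_1}=m^-\big[\xi^+|_{\rho^{-1}v},\,\xi^-|_{\rho v}\big]_{\xi^-|_v}.
\]
Again these agree if $q=1$. Otherwise $s^*$ leaves along~$\rho^{-1}v$. Let $B$ be the product in~\eqref{eq:halfturn} for the direction~$\rho^{-1}v$. The soliton $a_2$ crosses the images under~$\sigma$ of the corresponding saddle connections from right to left, so once more $g_{a_2}=g_sBg_{a_1}$. The clockwise boundary value of~\eqref{eq:halfturn} gives $B^2/(M_v^R)^-=(M^L_{s^*})^-\mu^2\xi_1\xi_3/\xi_{13}^2$. Hence, by~\eqref{eq:main},
\[
P_{a_2}=m^-Q_s\tau_s\frac{\mu\xi_1}{\xi_{13}^2}=m^-\frac{\xi_{21}}{\xi_{13}\xi_{23}}=m^-[\xi_2,\xi_1]_{\xi_3}.
\]
This completes the induction.
\end{proof}

\subsection{The wall-crossing formula}

Fix a general base point in~$D$. For general $z\in D$, let $G_z(\zeta)$ act on each line $\cL_y\subset V_z$ by $g_\gamma(\zeta)$, where $\gamma$ is the lift ending at~$y$ of the straight path from the base point to~$z$. Then $G_z(0)$ is an isomorphism of flat bundles $V|_D\to V'|_D$. We consider
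\[
\mathbf S_z(\Delta_\ell)=(G_z^-)^{-1}\prod_{\ell_a\subset\Delta_\ell}(1+X_a\epsilon_a)\ G_z^+,
\]
where the product is over solitons at~$z$, in counterclockwise order of their rays.

\begin{theorem}\label{thm:wall}
For each $\zeta\in\Delta_\ell$, the function $z\mapsto\mathbf S_z(\Delta_\ell)$ extends to a section of $\SL(V)$ over~$D$ which is parallel for~$\nabla^0_\zeta$.
\end{theorem}

\begin{proof}
In the notation above, put $P=(G_z^-)^{-1}P_{a_1}G_z^-$. Then
\[
P=\tau_v\,(M_v^\bullet)^-\,(g_{a_1}/g_\gamma^-)^2\cdot\Xsf_{a_1}\epsilon_{a_1}.
\]
The factor $\Xsf_{a_1}\epsilon_{a_1}$ is parallel. We claim that its coefficient is independent of~$z$. When $z$ crosses a saddle connection transverse to~$a_0$, the functions $g_{a_1}$ and $g_\gamma$ change by the same factor. When $y$ crosses the line through~$a_0$ from right to left, $M_v^\bullet$ changes by $B_v^{-2}$ and $g_\gamma$ changes by~$B_v^{-1}$. This proves the claim, so $P$ is parallel.

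Suppose that $a_0$ is not part of a saddle connection. Then $F_v=1$, the function $G_z$ does not jump on~$\ell$, and all solitons with ray in~$\Delta_\ell$ end at~$y$. Lemma~\ref{lem:telescope} gives $\mathbf S_z(\Delta_\ell)=1+P$.

Now suppose that $a_0$ is part of a saddle connection~$s$, and write $F=F_s$. The solitons ending at~$\sigma y$ give a second parallel section~$P^*$, associated with~$s^*$. The point $y$ is to the left of~$s$ exactly when $\sigma y$ is to the right of~$s^*$. By the definitions of $U_s$ and~$Q_s$, and by~\eqref{eq:F},
\[
\tr(PP^*)=-Q_s\tau_s\tau_{s^*}=1-F.
\]
Changing the base point multiplies $G_z$ by a diagonal factor independent of~$z$, so we may assume that the base point is to the left of~$s$. We use the splitting $\cL_y\oplus\cL_{\sigma y}$. On the left, $G_z^+=G_z^-$, and on the right, $G_z^+=G_z^-\diag(F,F^{-1})$. Lemma~\ref{lem:telescope} shows that the values of $\mathbf S_z(\Delta_\ell)$ on the two sides are
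\[
(1+P^*)(1+P/F)\qquad\text{and}\qquad(1+P)(1+P^*/F)\diag(F,F^{-1}).
\]
Let $x$ and $x'$ be the off-diagonal entries of $P$ and~$P^*$. Since $xx'=1-F$, both products equal
\[
\begin{pmatrix}1&x/F\\ x'&1/F\end{pmatrix}.\qedhere
\]
\end{proof}

\subsection{Hitchin's equations}

We regard $H(z)$ as a Hermitian form on $V'_z=V_z$.

\begin{proposition}\label{prop:harmonic}
The form $H$ extends to a smooth harmonic metric on $(V',\Phi)$ over $K\cap S^\circ$.
\end{proposition}

\begin{proof}
For general $z\in D$, continue the function $G_z(0)^{-1}\Psi_zG_z$ from the two edges of each sector $\Delta_\ell$ to its central ray. The result $\widehat\Psi_z$ solves a Riemann-Hilbert problem on the fixed rays~$\ell$, with jumps $\mathbf S_z(\Delta_\ell)$. It satisfies
\[
\widehat\Psi_z(0)=1,\qquad\widehat\Psi_z(\infty)^{-1}=G_z(0)H(z)G_z(0)=:\widehat H(z).
\]
Thus $\widehat H$ is the matrix of our Hermitian form in a parallel frame of~$V'$.

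By Theorem~\ref{thm:wall}, the jumps are smooth in $z\in D$. They tend to~$1$ faster than any power of $|\zeta|^{\pm1}$ at the ends of the rays. By Proposition~\ref{prop:linear}, the functions $\widehat\Psi_z$ and their continuations slightly across the rays are uniformly bounded. Montel's theorem therefore gives a bounded solution for every $z\in D$, and it is unique by Liouville's theorem. For $z$ near a given point~$z'$, the quotient $\widehat\Psi_z\widehat\Psi_{z'}^{-1}$ has jumps close to~$1$ in the weighted $H^1$ norm. By Lemma~\ref{lem:cauchy} it is given by a Neumann series. Hence $\widehat\Psi_z$ is smooth in~$z$, with derivatives bounded in~$\zeta$.

Because the jumps are parallel, the flat connection $\nabla_\zeta=\widehat\Psi\circ\nabla^0_\zeta\circ\widehat\Psi^{-1}$ is holomorphic in $\zeta\in\CC^*$. Its $(1,0)$ part has a simple pole at~$0$ and is regular at~$\infty$. Its $(0,1)$ part is regular at~$0$ and has a simple pole at~$\infty$. Evaluating at these two points gives
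\[
\nabla_\zeta=d+\widehat H^{-1}\partial\widehat H+\zeta^{-1}\Phi+\zeta\,\widehat H^{-1}\Phi^\dagger\widehat H.
\]
The flatness of this family is Hitchin's equation for~$\widehat H$.

Finally, $H$ is Hermitian of determinant one, so it is definite. The ball $K$ contains general points at distance at least~$L/4$ from the zeros, and there $H$ is positive by~\eqref{eq:growth}. Since $K\cap S^\circ$ is connected, $H$ is positive everywhere.
\end{proof}

\section{Solutions of Hitchin's equations}

In this section, we remove the truncation, extend the solution across the zeros, and identify the resulting Higgs bundle.

\subsection{The main result}

\begin{theorem}\label{thm:main}
For every $k$ there is a constant $L_0$ with the following property. Let $\phi$ be a holomorphic quadratic differential on a Riemann surface~$S$, with complete flat metric, zeros of order at most~$k$, and saddle connections of length at least~$L_0$. Let $V$ be a limiting configuration of type \textup{(R)} or~\textup{(S)}. Then:
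\begin{enumerate}
\item The series~\eqref{eq:matrix} defines a harmonic metric on $(V',\Phi)$, and the Higgs bundle and its metric extend smoothly across the zeros.
\item In type~\textup{(R)}, the extension is the Higgs bundle from which $V$ was constructed.
\item If $S$ is compact of genus at least two and the zeros are simple, then every $\SL_2(\CC)$-Higgs bundle with $-\det\Phi=\phi$ is the extension associated to some $V$ of type~\textup{(S)}.
\end{enumerate}
\end{theorem}

On a compact surface, \eqref{eq:sinh} has at most one solution, by the maximum principle. A Higgs bundle as in part~(3) is stable, so its harmonic metric is unique~\cite{Hitchin}. Theorems \ref{thm:real} and~\ref{thm:simple} therefore follow from Theorem~\ref{thm:main}, Proposition~\ref{prop:linear}, and Lemma~\ref{lem:hermitian}.

\subsection{Monodromy around a zero}

Fix $\zeta$ with $|\zeta|=1$ lying on no active ray of~$S$.

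\begin{lemma}\label{lem:monodromy}
For the truncated data, $\nabla_\zeta$ has trivial monodromy around every zero $p\in K$.
\end{lemma}

\begin{proof}
Take a small polygonal loop around~$p$ in general position. The solitons with ray through~$\zeta$ that end on this loop are those leaving $p$ in the $N$ directions over~$\zeta$. They cut the loop into $N$ arcs. Let $\nabla'$ be the parallel transport of $\nabla^0_\zeta$, multiplied on each line by~$g_\gamma(\zeta)$. By construction, $\Psi_z(\zeta)$ intertwines $\nabla'$ with~$\nabla_\zeta$ along each arc. At the endpoint of one of the $N$ solitons~$a$, we have
\begin{equation}\label{eq:stokes}
\Psi^{\mathrm{right}}=\Psi^{\mathrm{left}}(1+X_a\epsilon_a).
\end{equation}

Let $\langle\,,\rangle$ denote the volume form. For $x\in\CC$ put $\hat x=(x,1)\in\CC^2$ and $\nu_x=\langle\hat x,\cdot\,\rangle\hat x$, so that $\tr(\nu_x\nu_{x'})=-(x-x')^2$. For each of the $N$ directions~$v$, let $\xi(v)$ be the value of $\xi$ on~$v$ over~$\zeta$. Transport the nilpotent $m_v=\mu\,\xi(v)M_v\Xsf_a\epsilon_a$ by $\nabla'$ to the two adjacent arcs. On the arc between $v$ and~$\rho v$, equation~\eqref{eq:halfturn} says that
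\[
\tr(m_vm_{\rho v})=-(\xi(v)-\xi(\rho v))^2.
\]
Hence there is a $\nabla'$-parallel unimodular map $\Theta:V\to\CC^2$ on this arc, unique up to sign, which takes $m_v$ to~$\nu_{\xi(v)}$ and $m_{\rho v}$ to~$\nu_{\xi(\rho v)}$.

By the definition of~$\tau_v$, we have $X_a\epsilon_a=m_v[\xi(\rho^{-1}v),\xi(\rho v)]_{\xi(v)}$. The matrix $1+\nu_x[x',x'']_x$ commutes with~$\nu_x$ and takes the line through~$\hat x''$ to the line through~$\hat x'$. It follows that $\Theta$ satisfies~\eqref{eq:stokes} up to sign. Thus $\Theta\Psi^{-1}$ is a $\nabla_\zeta$-parallel trivialization around the loop, up to sign.

The map $\Theta$ is within $O(e^{-L})$ of its value for $\delta=0$, so we may compute the sign with $\delta=0$. We omit the exponential factors, which tend to~$1$ as the loop shrinks. Choose $e$ with $\epsilon_a=\langle e,\cdot\,\rangle e$, and put
\[
e_l=J^le,\qquad\psi_l=\mu^{-1/2}(x_l,x_l^{-1}),\qquad x_l=\xi(v)^{1/2}e^{\pi ijl/N}.
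\]
Then $\langle e_l,e_{l+1}\rangle=-1=\langle\psi_l,\psi_{l+1}\rangle$. So $\Theta$ sends the transport of $e_l$ to~$\psi_l$ on the arcs adjacent to~$\rho^lv$. After a full turn, the transport of~$e_N$ is $J^{2j-N}J^Ne=(-1)^je$, while $\psi_N=(-1)^j\psi_0$. The sign is therefore~$+1$.
\end{proof}

\subsection{Extension across the zeros}

We now prove part~(1) of Theorem~\ref{thm:main}. Let $K$ increase to~$S$. On a small disk in~$S^\circ$, the truncated matrices $\widehat H$ are harmonic metrics on the fixed Higgs bundle $(V,\Phi)$. They are uniformly bounded above and below, by \eqref{eq:Mg} and~\eqref{eq:growth}. The associated harmonic maps have bounded energy density, so interior estimates bound all of their derivatives. The same then holds for the Chern connections in unitary frames, and for the bounded holomorphic frames. Thus all derivatives of~$\widehat H$ are locally bounded.

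By Proposition~\ref{prop:linear} and Lemma~\ref{lem:truncation}, these metrics converge at general points, and hence they converge smoothly. So $H$ is a harmonic metric on $(V',\Phi)$. Lemma~\ref{lem:monodromy} passes to the limit.

On a punctured disk around a zero, the flat bundle $(V',\nabla_\zeta)$ is therefore trivial. The metric defines a harmonic map $f$ from the punctured disk to hyperbolic 3-space, and $|df|$ is a constant multiple of $|\Phi|_H$ \cite{Donaldson}. By~\eqref{eq:growth}, we have
\[
|df|\le C|H|\le Cr^{-2\beta}
\]
in the flat metric. Since $2\beta<1$, the map $f$ is bounded. Its distance to the smooth harmonic map on the disk with the same boundary values is bounded and subharmonic, and it vanishes on the boundary. Hence this distance is zero, and $f$ extends smoothly. Decomposing the flat connection with respect to the extended metric gives the required extension of the Higgs bundle. This proves part~(1).

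\subsection{Completing the proof}\label{sec:completing}

To prove part~(2), we use the following theorem of McCoy, Tracy, and Wu~\cite{MTW}. For $|T|<2$, the radial solution of $\Delta u=8\sinh2u$ with $u=(T/\pi+o(1))K_0(4r)$ as $r\to\infty$ satisfies
\begin{equation}\label{eq:MTW}
u=-\tfrac2\pi\arcsin(T/2)\log r+O(1)\qquad\text{as }r\to0.
\end{equation}

In type~(R), the automorphism $J$ is holomorphic and unitary. It therefore extends across the zeros, and the extension is an $\SL_2(\RR)$-Higgs bundle. Hence at each zero we have $u=-(1-2j'/N)\log r+O(1)$ for some integer $0<j'<N$. We must show that $j'=j$ when $L$ is large.

If this fails, there is a sequence of examples $u_1,u_2,\dots$ with $L\to\infty$ and with the same $N$, $j$, and $j'\ne j$. View them on the disk $r\le1$ of one flat cone. By \eqref{eq:Xbound} and the proof of Proposition~\ref{prop:linear}, they converge locally uniformly away from the vertex. The limit $u_\infty$ is given by~\eqref{eq:scalar} with a single soliton and $X_a=T_p\Xsf_a$. Each function $|u_l-u_1|$ is bounded and subharmonic, so it is bounded by its maximum on $r=1$. It follows that $u_\infty-u_1$ is bounded.

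On the other hand, $u_\infty$ is a radial solution on the whole cone, by part~(1). The $n$th term of its series is at most $(|T_p|K_0(4r)/\pi)^n$ in absolute value, so~\eqref{eq:MTW} applies with $T=T_p$. Since $\frac2\pi\arcsin(T_p/2)=1-2j/N$, we get $j'=j$, a contradiction. Thus the metric is mutually bounded with a smooth metric on~$E$ near each zero, and the extension is~$E$. This proves part~(2).

For part~(3), we return to the compact surface. Call an extension of $(V',\Phi)$ to an $\SL_2(\CC)$-Higgs bundle on~$S$ \emph{moderate} if its frames have polynomial growth at the zeros relative to parallel frames. A moderate extension is unique. Indeed, the zeros are simple, so an extension is locally a free module of rank one over $\mathcal O_\Sigma$. Two moderate extensions differ by a power of a uniformizer, and the determinant forces this power to be zero. The extension in part~(1) is moderate, by \eqref{eq:Mg} and~\eqref{eq:growth}.

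Let $(E,\Phi)$ be given. By~\cite{MSWW}, the bundle $E|_{S^\circ}$ has a flat Hermitian metric of determinant one and polynomial growth for which the eigenlines of~$\Phi$ are orthogonal. This is a limiting configuration $V_0$ of type~(S).

Let $W$ be the space of real harmonic 1-forms $\alpha$ on~$\Sigma$ with $\sigma^*\alpha=-\alpha$. For $\alpha\in W$, define $V_\alpha$ by multiplying the parallel transport of~$\cL$ by $\exp(i\int\alpha)$. For this configuration, $\gamma\mapsto\log g_\gamma(0)$ is a real anti-invariant cohomology class on~$\Sigma^\circ$. It vanishes on loops around the branch points, since these loops are invariant under~$\sigma$. So it is represented by a form $b(\alpha)\in W$.

The map $b:W\to W$ is bounded by~\eqref{eq:Mg}, and it is continuous by the remark after Lemma~\ref{lem:truncation}. Brouwer's fixed point theorem gives $\alpha$ with $\alpha=*b(\alpha)$. For this $\alpha$ the form $b(\alpha)+i\alpha$ is holomorphic. The flat line bundle on~$\Sigma$ with holonomy $\exp\int(b(\alpha)+i\alpha)$ is then holomorphically trivial. A suitably scaled trivialization gives an isomorphism $V'_\alpha\cong V_0$ of $\SL_2(\CC)$-Higgs bundles which is bounded, with bounded inverse, near the zeros. By uniqueness of moderate extensions, the extension of~$V'_\alpha$ is $(E,\Phi)$. This completes the proof of Theorem~\ref{thm:main}.

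\appendix
\section{Comparison with the thermodynamic Bethe ansatz}\label{app}

In this appendix, we assume that the zeros are simple and eliminate the functions~$\xi$ from our equations. Nothing above depends on this calculation.

\subsection{Eliminating the functions at the zeros}

Let $V$ be of type~(S). For a soliton $a$ ending at~$y$, let $\hat a$ be the path from $\sigma y$ to~$y$ that covers the same arc, pushed off the branch point. For a saddle connection~$s$, let $\hat s$ be the cycle $s+s^*$, pushed off in the same way. Put $\cX_s=U_s\Xsf_sg_{\hat s}$. By the definition of~$g$, we have
\begin{equation}\label{eq:TBA}
\cX_s(\zeta)=U_s\Xsf_s(\zeta)\exp\Bigg(\sum_{\{s',s'^*\}}\frac{\langle\hat s,\hat s'\rangle}{4\pi i}\int_{\ell_{s'}}\frac{\zeta'+\zeta}{\zeta'-\zeta}\log F_{s'}(\zeta')\frac{d\zeta'}{\zeta'}\Bigg),
\end{equation}
where $\langle\hat s,\hat s'\rangle$ is the intersection number.

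\begin{proposition}\label{prop:GMN}
We have $X_a=\Xsf_ag_{\hat a}$ and $F_s=1+\cX_s^-W_sW_{s^*}$. Here $W_s=1+\cX^-_{s'}W_{s'^*}$ if applying $\rho^{-1}$ to the initial direction of~$s$ gives the initial direction of a saddle connection~$s'$, and $W_s=1$ otherwise.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:truncation} we may use the truncated data. For a direction~$v'$ and $l\in\mathbb Z/3$, put
\[
x_l^\pm=\xi^\pm|_{\rho^lv'},\qquad d_l^\pm=x_l^\pm-x_{l+1}^\pm,\qquad d_l=x_l^+-x_{l+1}^-.
\]
Then $F_{\rho^lv'}=d_l^-d_{l-1}^+/(d_{l-1}d_l)$. The function $\tau=\mu\xi\,[\xi\circ\rho^{-1},\xi\circ\rho]_\xi$ on~$C_p$ has boundary values $\tau^\pm=\mu x_0^\pm d_1^\pm/(d_0^\pm d_2^\pm)$. These formulas give
\[
\tau\cdot(\tau\circ\rho^{-1})=e^{-n},\qquad\exp(c^L_{v'})\,\frac{\tau^+}{\tau^-}=\frac{F_{\rho^2v'}}{F_{v'}F_{\rho v'}}.
\]
Consider the function equal to $M_v\tau$ on the half plane centered on~$v$ and to $M_v/\tau$ on the half plane centered on~$\sigma v$. By the first identity, the terms $n$ make no contribution to its jumps. On $C_p$ the map $\rho$ is rotation by~$-2\pi$ and $\sigma$ is rotation by~$3\pi$. The second identity and~\eqref{eq:jumps} therefore show that this function has the same jumps as $\prod B_s$, where $s$ leaves strictly between $v$ and~$e^{3\pi i}v$. The logarithms of both functions take opposite values at $0$ and~$\infty$, so the functions are equal.

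This product is the contribution of the branch point to $g_{\hat a}$ or~$g_{\hat s}$. Hence $X_a=\Xsf_ag_{\hat a}$, and~\eqref{eq:F} becomes $F_s=1+\cX_s^-W_sW_{s^*}$ with $W_v=\tau_v/\tau^-|_v$. Finally,
\[
W_{v'}-1=\frac{(x_2^+-x_2^-)(x_1^--x_0^-)}{(x_2^+-x_0^-)(x_2^--x_1^-)}=\frac{F_{\rho^{-1}v'}-1}{W_{\rho^{-1}v'}},
\]
which gives the recursion.
\end{proof}

\subsection{Link with BPS invariants}

Let $s$ be a saddle connection on the original surface that shares no zero with any other parallel saddle connection. If $s$ is not closed, then $W_s=W_{s^*}=1$, and
\[
F_s=1+\cX_s.
\]
If $s$ is closed, then it bounds a cylinder. After exchanging $s$ and~$s^*$ if necessary, we have $W_{s^*}=1$ and $W_s=1+\cX_sW_s$, so
\[
F_s=(1-\cX_s)^{-1}.
\]
A cylinder with two such boundary components thus contributes the exponent~$-2$. We recover the BPS invariants $1$ and~$-2$, with the signs prescribed by the distinguished point of the twisted torus in~\cite{Allegretti}. With these factors, \eqref{eq:TBA} is the integral equation of~\cite{GMN1}. Together with~\eqref{eq:linear}, it is the system of~\cite[Section~5.6]{GMN3}, up to sign conventions and the choice of gauge. The recursion in Proposition~\ref{prop:GMN}, which has the shape of the spectrum generator of~\cite{GMN2}, supplies the factors for all other configurations of parallel saddle connections.

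\end{document}
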